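\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ta}{\tilde\alpha}
\newcommand{\tb}{\tilde\beta}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}

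\begin{document}

\title[Degenerations of Cohen--Macaulay modules over cusps]{Degenerations of Cohen--Macaulay modules over cusp singularities and linking numbers of closed orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Maximal Cohen--Macaulay modules over a cusp surface singularity form families indexed by finite sums of closed orbits of an Anosov flow. We determine when one family lies in the closure of another. This is done for every cusp and in every rank, for modules with no summand in the family of the free module. The family $\alpha$ lies in the closure of the family $\beta$ exactly when $\alpha-\beta$ is null-homologous and links every other closed orbit non-negatively.

We also express these linking numbers as differences of lengths of Hom modules, so that the Hom inequalities force degeneration between homologous families. The closure order admits cancellation, and it is reversed on passing to the dual cusp. For $x^p+y^q+z^r-xyz$, the criterion compares linking numbers of closed geodesics of the hyperbolic orbifold $\mathbb{P}^1_{p,q,r}$.
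\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Over a normal complex surface singularity, the maximal Cohen--Macaulay (MCM) modules are the vector bundles on the punctured spectrum. There are finitely many indecomposable ones exactly for quotient singularities, by Auslander \cite{Au} and Esnault \cite{Es}. Kahn \cite{Ka} proved that simple elliptic singularities are tame. Drozd--Greuel--Kashuba \cite{DGK} proved the same for cusps, and Burban--Drozd \cite{BD} for degenerate cusps. In the last two cases the one-parameter families are labeled by cyclic words.

Cho--Jeong--Kim--Rho \cite{CJKR} found a geometric meaning for these words in the case of $xyz$. Under homological mirror symmetry they become closed geodesics in a pair of pants, and the parameter becomes a holonomy. One aim of such a dictionary is to read properties of modules off the curves.

A classification lists the families, but does not say how they fit together. We ask the following questions. When is a module in one family a limit of modules in another? Can this be seen on the closed geodesics? Is it decided by the lengths of Hom modules?

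This is the degeneration problem. For finite-dimensional algebras it was studied by Riedtmann \cite{Ri}, Bongartz \cite{Bo} and Zwara \cite{Zw}. The Hom inequalities decide it in finite representation type, but not in general. Families of strings and bands over gentle algebras are considered by Marquardt \cite{Ma}. Yoshino \cite{Yo} developed the theory for MCM modules. The explicit results there concern rings of finite or countable type, such as rational double points \cite{Is,HY} and $(A_\infty)$-singularities \cite{HTY}. We know of no earlier description of the closure relations for a cusp. In this paper we answer the three questions for all cusps, of any embedding dimension, apart from the summands in one family.

Let $L\cong\Z^2$, $V=L\otimes\R$ and $T=V/L$. Let $\varphi\in SL(L)$ have eigenvalues $e^{\pm\tau}$ with $\tau>0$. Choose coordinates $u,s$ on $V$ with $u\circ\varphi=e^{\tau}u$ and $s\circ\varphi=e^{-\tau}s$, and put $V_+=\{u>0,\ s>0\}\cup\{0\}$. The complete local ring of any cusp has the form \cite{Hi,Od}
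$$R=\Big\{\sum_{m\in L\cap V_+}c_mz^m\ \Big|\ c_m\in\C,\ c_{\varphi m}=c_m\Big\}.$$
We write $\fm$ for its maximal ideal. The \emph{dual cusp} $R^\vee$ is obtained by replacing $s$ with $-s$; see \cite{Na}.

The same data define the $3$-manifold
$$Y=(T\times\R)\big/\big((x,\theta+\tau)\sim(\varphi x,\theta)\big),\qquad\text{oriented by }ds\wedge du\wedge d\theta,$$
with the Anosov flow $\partial_\theta$. A closed orbit $\gamma$ is a finite $\varphi$-orbit in $T$, and $|\gamma|$ denotes its cardinality. The orbit of $0$ is called $o$. An \emph{orbit set} is a finite sum of closed orbits with positive integer coefficients.

An \emph{orbit datum} is a finite-dimensional vector space $W=\bigoplus_{x\in T}W_x$ with an automorphism $\Phi$ such that $\Phi W_x=W_{\varphi x}$. Its \emph{type} is the orbit set $\sum_x(\dim W_x)[x]$. It defines the $R$-module
$$M(W)=\Big\{\sum_{p\in V_+}w_pz^p\ \Big|\ w_p\in W_{p\bmod L},\ w_{\varphi p}=\Phi w_p\Big\}.$$
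We use the classification in the following form.

\begin{thm}\label{thm:class}
The assignment $W\mapsto M(W)$ is a bijection from isomorphism classes of orbit data to isomorphism classes of MCM $R$-modules. The rank of $M(W)$ is $\dim W$.
\end{thm}

Thus an indecomposable module is given by a closed orbit, an eigenvalue $\lambda\in\C^*$ and the size of a Jordan block. This parametrization differs from the one in \cite{DGK}. It is the one expected from flat connections \cite{EG}, and for rank one see \cite{NR}. Lacking a reference, we prove it in Appendix \ref{app}.

Let $K$ be an algebraic closure of $\C((t))$, and let $R_K$ be the ring defined as above with coefficients in $K$.

\begin{defn}
An MCM $R$-module $N$ is a \emph{degeneration} of an $R_K$-module $M$ if there is a finitely generated $R[[t]]$-module $\cM$ without $t$-torsion such that $\cM/t\cM\cong N$ and $\cM\otimes R_K\cong M$.
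\end{defn}

The eigenvalues of $M$ may depend on $t$, so this notion describes closures of families.

Let $\alpha$ and $\beta$ be homologous orbit sets not containing $o$, and let $Z$ be a $2$-chain in $Y$ with $\partial Z=\alpha-\beta$. For a closed orbit $\gamma$ outside $\alpha\cup\beta$ we put
$$\lk(\alpha-\beta,\gamma)=Z\cdot\gamma-|\gamma|\,Z\cdot o.$$
This is independent of $Z$, because $H_2(Y)$ is generated by the fiber. Our main theorem is the following.

\begin{thm}\label{thm:main}
Let $\alpha$ and $\beta$ be orbit sets not containing $o$. The following are equivalent.
\begin{enumerate}
\item Some module of type $\alpha$ is a degeneration of a module of type $\beta$.
\item Every module of type $\alpha$ is a degeneration of a module of type $\beta$.
\item $\alpha$ and $\beta$ are homologous, and $\lk(\alpha-\beta,\gamma)\ge0$ for every closed orbit $\gamma$ outside $\alpha\cup\beta$.
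\item $\alpha$ and $\beta$ are homologous, and $\lk(\alpha-\beta,\gamma)\ge0$ for all but finitely many $\gamma$.
\item $\beta$ has a tight smoothing of type $\alpha$ (Definitions \ref{def:diagram} and \ref{def:exc}).
\end{enumerate}
\end{thm}

We write $\alpha\preceq\beta$ when these conditions hold. Condition (5) says that $\alpha$ is obtained by smoothing crossings in a planar diagram of $\beta$, with no superfluous crossing of $o$. By a theorem of Landry--Minsky--Taylor \cite{LMT}, which we do not use, condition (3) says that $\alpha-\beta$ bounds a surface missing $o$ whose interior is positively transverse to the flow.

The linking numbers can be recovered by commutative algebra.

\begin{thm}\label{thm:hom}
For each closed orbit $\gamma\neq o$ there are an integer $d\geq1$ and an $\fm$-primary ideal $I$ with the following property. If $N$ and $M$ are MCM $R$-modules of homologous types $\alpha$ and $\beta$, containing neither $o$ nor $\gamma$, then
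$$\len\Hom(N,R/I)-\len\Hom(M,R/I)=d\cdot\lk(\alpha-\beta,\gamma).$$
In particular, suppose that $N$ and $M$ have homologous types not containing $o$, and that the left side is non-negative for every $\fm$-primary ideal $I$. Then $N$ is a degeneration of a module of the same type as $M$.
\end{thm}

\begin{cor}\label{cor:order}
On orbit sets not containing $o$, the relation $\preceq$ is a partial order with the following properties.
\begin{enumerate}
\item If $\alpha+\alpha'\preceq\beta+\alpha'$, then $\alpha\preceq\beta$.
\item If $d\alpha\preceq d\beta$ for some $d\ge1$, and $\alpha,\beta$ are homologous, then $\alpha\preceq\beta$.
\item $\alpha\preceq\beta$ holds for $R$ if and only if $\beta\preceq\alpha$ holds for the dual cusp $R^\vee$.
\end{enumerate}
\end{cor}

For hypersurface cusps we return to closed geodesics. The unit tangent bundle $Y_{p,q,r}$ of the hyperbolic orbifold $\mathbb{P}^1_{p,q,r}$ is a rational homology sphere, so it has ordinary linking numbers.

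\begin{cor}\label{cor:geod}
Let $R=\C[[x,y,z]]/(x^p+y^q+z^r-xyz)$ with $\frac1p+\frac1q+\frac1r<1$. There is a closed geodesic $\gamma_0$ of $\mathbb{P}^1_{p,q,r}$ such that the closed orbits other than $o$ correspond bijectively to the oriented primitive closed geodesics other than $\gamma_0$. For a suitable orientation of $Y_{p,q,r}$, we have $\alpha\preceq\beta$ if and only if $\alpha$ and $\beta$ are homologous in $Y_{p,q,r}\setminus\gamma_0$ and
$$\lk(\alpha,\gamma)\ge\lk(\beta,\gamma)\quad\text{for every closed geodesic $\gamma$ outside }\alpha\cup\beta.$$
\end{cor}

\begin{remark}
The excluded orbit $o$ carries a single family of indecomposables, the one containing $R$. Our proof uses that $\alpha-\beta$ does not link $o$. This can fail when free summands appear in the general fiber, and we do not determine those degenerations. We also do not treat degenerate cusps. The bijection in Corollary \ref{cor:geod} comes from a Birkhoff section, and we do not compare it with the mirror functor of \cite{CJKR}.
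\end{remark}

There are two main steps in the proof. We first show that in any family of bundles on the punctured spectrum, the failure of sections to specialize is measured by linking numbers. This uses the local Euler characteristic of Wahl \cite{Wa}, and it gives the necessity of (3).

The harder step is to construct a smoothing from the inequalities. The diagram of $\beta$ has a dense set of crossings, so we do not choose them one at a time. We obtain the whole smoothing from a single minimization formula \eqref{eq:rho}. That formula combines two known ideas. One is the description of Demazure products by min-plus multiplication, due to Tiskin and Chan--Pflueger (see \cite{Pf}). The other is Ma\~n\'e's action potential \cite{Mn}. The closure order on zip strata \cite{PWZ} and the cut-and-paste theorem for curves on surfaces \cite{NC} served as models for condition (5).

The paper is organized as follows. Section \ref{sec:alg} sets up toric resolutions and local Euler characteristics. Section \ref{sec:geo} introduces fronts and computes linking numbers from them. In Section \ref{sec:fam} we build families of modules from fronts. In Section \ref{sec:front} we build a tight smoothing from the linking inequalities. Section \ref{sec:proofs} deduces the results on general cusps, and Section \ref{sec:T} treats hypersurface cusps and an example.

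\section{Preliminaries on Algebra}\label{sec:alg}

We write $U=\operatorname{Spec}R\setminus\{\fm\}$ and identify MCM modules with vector bundles on $U$. Everything below applies equally over $K$.

\subsection{Toric resolutions}
For $\theta\in\R$ put $\ell_\theta=e^\theta u+e^{-\theta}s$, so that $\ell_\theta\circ\varphi=\ell_{\theta+\tau}$. The function $\ell(p):\theta\mapsto\ell_\theta(p)$ is the \emph{strand} of $p\in V$. We have
\begin{equation}\label{eq:strand}
\begin{aligned}
|\ell(p)|&\ge2|u(p)s(p)|^{1/2}&&\text{if }u(p)s(p)>0,\\
\operatorname{sign}(u(p))\,\tfrac{d}{d\theta}\ell(p)&\ge2|u(p)s(p)|^{1/2}&&\text{if }u(p)s(p)<0.
\end{aligned}
\end{equation}
The forms $u$ and $s$ are injective on $L_\Q=L\otimes\Q$. In a $\varphi$-stable lattice in $L_\Q$, only finitely many $\varphi$-orbits have $|us|$ below a given bound.

Call $\theta$ \emph{rational} if $\ell_\theta$ is a positive multiple of a primitive integral form. A \emph{fan} is a $\tau$-periodic discrete set of rational times $\cdots<\theta_k<\theta_{k+1}<\cdots$ such that consecutive primitive forms $v_k,v_{k+1}$ are a basis of $\Hom(L,\Z)$. We put $I_k=[\theta_k,\theta_{k+1}]$. Any finite set of rational times lies in a fan.

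A fan defines a toric surface containing an infinite chain of projective lines $E_k$. Let $\mathfrak{Y}$ be its completion along the chain. It has a chart for each $I_k$, with the monomials $z^m$ such that $\ell(m)\geq0$ on $I_k$. The charts of $I_{k-1}$ and $I_k$ meet in the chart of $\theta_k$. The quotient $\mathfrak{Y}/\varphi$ is the completion of a resolution $X\to\operatorname{Spec}R$ along its exceptional cycle $E$, and $\omega_X=\cO(-E)$ \cite{Hi,Od}. By Grothendieck's existence theorem we may define bundles on $X$, and families of them, on this completion. Outside the appendix, fans have at least three times in a period.

\subsection{Local Euler characteristics}
For a torsion-free sheaf $F$ on $X$ put
$$\delta(F)=\dim H^0(U,F)/H^0(X,F)+\dim H^1(X,F).$$
If $F'\subset F$ has quotient $Q$ supported on $E$, the long exact sequence gives
\begin{equation}\label{eq:delta}
\delta(F')=\delta(F)+\chi(Q).
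\end{equation}
Let $c_1(F)$ be the $\Q$-cycle supported on $E$ that has the same degree as $\det F$ on each $E_k$. For a vector bundle $G$ on $X$ put
$$b_G(F|_U)=\delta(F\otimes G)-\rk G\cdot\delta(F)+c_1(F)\cdot c_1(G).$$
This depends only on $F|_U$ and $G$. Indeed, in the situation of \eqref{eq:delta} we have $\chi(Q\otimes G)-\rk G\cdot\chi(Q)=[Q]\cdot c_1(G)$ and $c_1(F')=c_1(F)-[Q]$. Both $\delta$ and $b_G$ are unchanged by extension of the ground field.

A \emph{family of bundles} is a vector bundle $\cE$ on the regular scheme $\mathcal{U}=\operatorname{Spec}R[[t]]\setminus V(\fm)$. It has a special fiber $\cE_0$ on $U$ and a general fiber $\cE_\eta$ over $K$. The module $\cM=H^0(\mathcal{U},\cE)$ is finitely generated and reflexive. We define the \emph{colength}
$$n(\cE)=\dim H^0(U,\cE_0)\big/(\cM/t\cM).$$
A module that gives a degeneration is MCM over $R[[t]]$, hence reflexive and locally free on $\mathcal{U}$. So degenerations are the same as families with $n(\cE)=0$.

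\begin{lemma}\label{lem:colength}
Let $\cF$ be a reflexive extension of $\cE$ to $X\times_R R[[t]]$. Then $n(\cE)=\delta(\cF_0)-\delta(\cF_\eta)$. Moreover
\begin{equation}\label{eq:b}
b_G(\cE_0)-b_G(\cE_\eta)=n(\cE\otimes G)-\rk G\cdot n(\cE).
\end{equation}
\end{lemma}
\begin{proof}
The sheaf $\cF_0$ is torsion-free. The modules $P=\cM/H^0(\cF)$ and $H=H^1(\cF)$ are finite over $\C[[t]]$, and $\delta(\cF_\eta)=\rk P+\rk H$. Write $H[t]$ for the kernel of $t$ on $H$. The module $H^0(\cF)/t$ has colength $\dim H[t]$ in $H^0(\cF_0)$ and colength $\rk P$ in $\cM/t\cM$. Also $H^1(\cF_0)=H/tH$. Therefore
$$\delta(\cF_0)=n(\cE)+\rk P-\dim H[t]+\dim H/tH=n(\cE)+\delta(\cF_\eta).$$
Apply this to $\cF$ and to $\cF\otimes G$. Since $c_1(\cF_0)=c_1(\cF_\eta)$, we get \eqref{eq:b}.
\end{proof}

\subsection{Weighted bundles}\label{sec:weighted}
Let $L'=\frac1{n_0}L$, where $n_0$ is chosen so that $L'$ contains the points of $L_\Q$ under consideration. There will be finitely many of these modulo $L$. Choose $j\ge3$ such that $\varphi^j$ acts trivially on $L'/L$. The pair $(L',\varphi^j)$ and the same fan define $\mathfrak{Y}'$, $X'$, $E'$ and $U'$. The finite group $\Gamma=\Hom(L'/L,\C^*)\rtimes\Z/j$ acts on $X'$ with quotient $X$, and it acts freely on $U'$.

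A \emph{weighted bundle} is a $\Gamma$-equivariant vector bundle $F$ on $X'$. Equivalently, it is an $L'/L$-graded vector bundle on $\mathfrak{Y}'$ with a compatible action of $\varphi$. For a closed orbit $\gamma\subset L'/L$, the sum of the graded pieces of degrees $-x$, $x\in\gamma$, descends to a vector bundle $F_\gamma$ on $X$.

An orbit datum defines the weighted bundle $F(W)=W\otimes\cO_{\mathfrak{Y}'}$, with $W_x$ in degree $-x$. Put $\cE(W)=F(W)_o|_U$. This construction commutes with tensor products and duals. Let $\cE_\gamma$ be the bundle of the permutation datum $\C^\gamma$. For every weighted bundle $F$ we have
\begin{equation}\label{eq:twist}
F_\gamma|_U=F_o|_U\otimes\cE_\gamma^\vee.
\end{equation}

\begin{lemma}\label{lem:rigid}
A weighted bundle that is trivial on each component of $E'$ is isomorphic to some $F(W)$. We have $H^0(U,\cE(W))=M(W)$. If $\gamma$ does not occur in the type of $W$, then $\delta(F(W)_\gamma)=0$.
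\end{lemma}
\begin{proof}
Let $N$ be any bundle on $X'$ that is trivial on each component of $E'$. A non-zero effective exceptional cycle $D$ has a component $E'_k$ with $D\cdot E'_k<0$. Induction on $D$ gives $H^0(D,N(D)|_D)=0$. It follows that $H^0(X',N)=H^0(U',N)$. The same vanishing for $N^\vee$, together with duality on $D$, gives $H^1(X',N(-E'))=0$.

Let $F$ be as in the statement. It is trivial on the infinite chain. Its sections there form an orbit datum $W$, and $F(W)|_{E'}\cong F|_{E'}$ equivariantly. Taking $N=\mathcal{H}om(F(W),F)$, we can lift this isomorphism to $X'$ and then average it over $\Gamma$.

The invariant sections of degree $0$ of $W\otimes\cO_{\mathfrak{Y}'}$ are the series defining $M(W)$. Finally, $H^1(X',F(W))=H^1(E',F(W))$ is the space of coinvariants of $\Phi^j$ on $W$. If $\gamma$ does not occur in the type, this space vanishes in the degrees $-x$ for $x\in\gamma$.
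\end{proof}

\section{Preliminaries on Geometry}\label{sec:geo}

\subsection{Homology classes}
We have $H_1(Y)=\Z\oplus L/(\varphi-1)L$, and $\varphi-1$ identifies the group of fixed points in $T$ with $L/(\varphi-1)L$. Hence two orbit sets are homologous exactly when they have the same number of points and the same sum in $T$.

\begin{lemma}\label{lem:homologous}
The special and general fibers of a family of bundles have homologous types.
\end{lemma}
\begin{proof}
The ranks agree. If $x$ is the sum of the points in the type of $W$, then $\det W$ has type $[x]$. The coefficient of $E_k$ in $c_1(F(\det W)_o)$ is congruent to $-v_k(x)$ modulo $\Z$. So $x$ is determined by the class, modulo integral cycles, of $c_1$ of any extension of $\cE(W)$. This class is constant in a family.
\end{proof}

\subsection{Fronts}
For an orbit set $\alpha$, let $\ta$ be the set of pairs $(p,i)$, where $p\in V$ lies over a point of $\alpha$ and $i$ runs from $1$ to the multiplicity of that point. The lattice $L$ and the map $\varphi$ act on the first entry. We call these pairs \emph{labels}, and usually write just $p$.

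\begin{defn}
A \emph{front} of type $\alpha$ is a collection of continuous functions $f_p:\R\to\R$, for $p\in\ta$, such that
$$f_{p+m}=f_p+\ell(m)\quad(m\in L),\qquad f_{\varphi p}(\theta)=f_p(\theta+\tau).$$
We also require that, for some fan, each $f_p$ agrees on each $I_k$ with a strand $\ell(q)$, $q\in L_\Q$. The \emph{straight front} is $f_p=\ell(p)$. A front is \emph{ordered} if $f_{(p,i)}\le f_{(p,i+1)}$ for all $p$ and $i$.
\end{defn}

The differences $f_p-\ell(p)$ are periodic, so they and their derivatives are uniformly bounded.

A \emph{reflection} is an $L$-equivariant involution of $\ta$ that exchanges two labels $p,p'$ in different $L$-orbits and fixes the other $L$-orbits pointwise. It is a reflection \emph{at $\theta$} for $f$ if $f_p(\theta)=f_{p'}(\theta)$. The \emph{displacement} of an $L$-equivariant bijection $\sigma$ between sets of labels is $\sum_{p\bmod L}(\sigma p-p)\in V$. We use the elementary fact that in a wreath product $A\wr S_r$, with $A$ abelian, the kernel of the sum map to $A$ is generated by the conjugates of transpositions.

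\begin{defn}\label{def:diagram}
Fronts $f$ of type $\alpha$ and $g$ of type $\beta$ have the \emph{same diagram} if there are a fan, with $h$ times in a period, and $L$-equivariant bijections $\iota_k:\ta\to\tb$ such that
\begin{itemize}
\item $f_p=g_{\iota_kp}$ on $I_k$, and $\iota_k\circ\varphi=\varphi\circ\iota_{k+h}$;
\item $\iota_k^{-1}\iota_{k-1}$ is a product of reflections at $\theta_k$.
\end{itemize}
If $g$ is straight, we call $f$ a \emph{smoothing} of $\beta$.
\end{defn}

\begin{lemma}\label{lem:exist}
Homologous orbit sets admit fronts with the same diagram.
\end{lemma}
\begin{proof}
There is an $L$-equivariant bijection $\iota:\ta\to\tb$ of displacement zero. The bijection $\varphi^{-1}\iota\varphi$ also has displacement zero, so it equals $\iota\sigma_1\cdots\sigma_e$ for some reflections $\sigma_k$. Take a fan with $h>e$. For $0\le k<h$ choose $L$-equivariant values $f_p(\theta_k)\in\ell_{\theta_k}(L_\Q)$, such that $\sigma_k$ is a reflection at $\theta_k$ for $1\le k\le e$. Extend these by $\varphi$, and interpolate by strands. Put $\iota_k=\iota\sigma_1\cdots\sigma_{\min(k,e)}$ for $0\le k\le h$, extend by $\varphi$, and define $g_{\iota_kp}=f_p$ on $I_k$.
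\end{proof}

\subsection{Excess and linking numbers}
For a function $\psi$ that is a strand on each $I_k$, let $\nu(\psi)$ be the number of sign changes in the sequence $\psi(\theta_k)$. Here zero counts as positive. By \eqref{eq:strand}, refining the fan does not change $\nu$.

\begin{defn}\label{def:exc}
For a front $f$ of type $\alpha$ and a closed orbit $\gamma$ outside $\alpha$, the \emph{excess} is
$$\exc(f,\gamma)=\frac12\sum_{(p,y)}\Big(\nu\big(f_p-\ell(y)\big)-\nu\big(\ell(p-y)\big)\Big).$$
The sum is over $\ta\times\tilde\gamma$ modulo the diagonal action of $L$ and $\varphi$. The front is \emph{tight} if $\exc(f,o)=0$.
\end{defn}

The two functions in a term have the same signs near $\pm\infty$, and the second changes sign at most once. So each term is a non-negative even integer. By \eqref{eq:strand} it vanishes when $|us|$ is large at $p-y$, so the sum is finite.

\begin{lemma}\label{lem:link}
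Let $f$ and $g$ be fronts of types $\alpha$ and $\beta$ with the same diagram. If $o$ and $\gamma$ lie outside $\alpha\cup\beta$, then
$$\lk(\alpha-\beta,\gamma)=\exc(f,\gamma)-\exc(g,\gamma)-|\gamma|\big(\exc(f,o)-\exc(g,o)\big).$$
\end{lemma}
\begin{proof}
On $V\times\R$ use the coordinates $(\ell_\theta,\frac{d}{d\theta}\ell_\theta,\theta)$, which are positively oriented. Lift $f_p$ to the curve $(f_p,f_p',\theta)$, inserting a straight segment at each break. Where $f_p=\ell(q)$, this curve is the flow line through $q$. These curves project to a $1$-cycle $\hat f$ in $Y$.

We claim that $\hat f=\hat g$. The pieces of flow lines agree. At $\theta_k$, write $f_p=\ell(q_p)$ on $I_k$ and $\sigma=\iota_k^{-1}\iota_{k-1}$. The inserted segments differ by $\sum_{p\bmod L}[q_p,q_{\sigma p}]$. This expression is additive in $\sigma$ and vanishes for a reflection at $\theta_k$, which proves the claim.

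Linear interpolation gives a $2$-chain $C(f)$ with boundary $\hat f-\alpha$. Lower the first coordinate of $\gamma$ slightly, so that $\gamma$ misses $\hat f$. For each pair $(p,y)$, the intersection number with $C(f)$ is the winding of the lift of $f_p$ around the flow line of $y$, minus the winding of the flow line of $p$. The curve $(\psi,\psi')$ makes a clockwise half turn for each sign change of $\psi$. Hence $C(f)\cdot\gamma=-\exc(f,\gamma)$. Now take $Z=C(g)-C(f)$.
\end{proof}

\section{Families Arising from Fronts}\label{sec:fam}

Let $(W,\Phi)$ have type $\alpha$. Choose bases $w_{x,i}$ of the spaces $W_x$ such that $\Phi w_{x,i}$ is a combination of the $w_{\varphi x,i'}$ with $i'\ge i$. Let $\Phi_0$ be the permutation $w_{x,i}\mapsto w_{\varphi x,i}$. For a label $(p,i)$ put $e_{(p,i)}=w_{p\bmod L,\,i}\,z^p$.

Let $f$ be a front of type $\alpha$. We assume that $f$ is ordered or that $\Phi=\Phi_0$. Define a weighted bundle $F(f,\Phi)$ by giving the monomial $z^me_p$, for $m\in L'$, the order $f_p+\ell(m)$. Over the chart of $I_k$ the bundle is spanned by the monomials whose order is non-negative on $I_k$. It is free there, with basis $z^{-q}e_p$, where $f_p=\ell(q)$ on $I_k$. Our assumption ensures that $\varphi$ acts on it through $\Phi$. The straight front gives $F(W)$, and for every $f$ the bundle $F(f,\Phi)_o$ extends $\cE(W)$.

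\begin{lemma}\label{lem:count}
If $\gamma$ lies outside $\alpha$, then $\delta(F(f,\Phi)_\gamma)=\exc(f,\gamma)$.
\end{lemma}
\begin{proof}
For the straight front this is Lemma \ref{lem:rigid}. Both $f$ and the straight front lie above their pointwise minimum, which is ordered if $f$ is. So it suffices to compare two fronts $f\ge f^-$.

The quotient $Q=F(f,\Phi)_\gamma/F(f^-,\Phi)_\gamma$ is supported on $E$. Its \v{C}ech complex for the toric charts is a direct sum over the $\varphi$-orbits of the monomials $z^{-y}e_p$. Put $J=\{k: f_p(\theta_k)\ge\ell_{\theta_k}(y)\}$, and define $J^-\subset J$ in the same way for $f^-$. The summand of $(p,y)$ has a basis vector in degree $1$ for each element of $J\setminus J^-$. It has one in degree $0$ for each pair $\{k,k+1\}$ contained in $J$ but not in $J^-$. Its Euler characteristic is therefore
$$\tfrac12\big(\nu(f^-_p-\ell(y))-\nu(f_p-\ell(y))\big).$$
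Thus $\chi(Q)=\exc(f^-,\gamma)-\exc(f,\gamma)$, and \eqref{eq:delta} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:switch}
Let $f$ and $g$ have the same diagram. There is a family of weighted bundles over an open subset of $\mathbb{A}^1$ containing $0$ and $1$, with fiber $F(f,\Phi)$ at $t=0$ and fiber $F(g,\Phi_0)$ at $t=1$.
\end{lemma}
\begin{proof}
A reflection $\sigma$ at $\theta_k$ acts by $e_p\mapsto e_{\sigma p}$ as a graded involution of $F(f,\Phi)$ over the chart of $\theta_k$. The operator $(1-t)+t\sigma$ is invertible for $t\ne\frac12$.

For $1\le k\le h$, write $\iota_k^{-1}\iota_{k-1}$ as a product of reflections at $\theta_k$. Glue the chart of $I_{k-1}$ to the chart of $I_k$ by the corresponding product of operators $(1-t)+t\sigma$. Identify the charts of $I_h$ and $I_0$ by $\varphi$, acting through $(1-t)\Phi+t\Phi_0$. This is invertible outside a finite set of values of $t$ that avoids $0$ and $1$.

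At $t=0$ nothing has changed. At $t=1$, the maps $e_p\mapsto e_{\iota_kp}$ identify the result with $F(g,\Phi_0)$.
\end{proof}

\begin{prop}\label{prop:b}
Let $N$ and $M$ have homologous types $\alpha$ and $\beta$, containing neither $o$ nor $\gamma$. On a sufficiently fine fan, let $G$ be a bundle extending $\cE_\gamma^\vee$. Then
$$b_G(N)-b_G(M)=\lk(\alpha-\beta,\gamma).$$
Consequently, for any family of bundles with special type $\alpha$ and general type $\beta$,
\begin{equation}\label{eq:colink}
n(\cE\otimes\cE_\gamma^\vee)-|\gamma|\,n(\cE)=\lk(\alpha-\beta,\gamma).
\end{equation}
\end{prop}
\begin{proof}
Consider a family as in Lemma \ref{lem:switch}. By Lemma \ref{lem:colength} and \eqref{eq:twist}, the number
$$b_G(F_o|_U)-\delta(F_\gamma)+|\gamma|\,\delta(F_o)$$
is the same at any closed point as at the generic point. Compare $t=0$ with $t=1$. Lemmas \ref{lem:count} and \ref{lem:link} then give the first formula for the two modules at the ends of this family.

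Three such families join $N$ to $M$. The first has $f=g$ straight, and joins $N$ to the module of type $\alpha$ with $\Phi=\Phi_0$. The second comes from Lemma \ref{lem:exist}, and joins that module to the one of type $\beta$ with $\Phi=\Phi_0$. The third joins this to $M$. Adding the three identities proves the first formula. Applied over $K$, together with \eqref{eq:b}, it gives \eqref{eq:colink}.
\end{proof}

\begin{prop}\label{prop:suff}
Suppose that $\alpha$ and $\beta$ do not contain $o$, and let $f$ be a tight smoothing of $\beta$ of type $\alpha$. Then some module of type $\alpha$ is a degeneration of a module of type $\beta$. If $f$ is ordered, then every module of type $\alpha$ is.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:switch} with $g$ straight. The fiber at $t=1$ is trivial on each component of $E'$, and this is an open condition. By Lemma \ref{lem:rigid}, the general fiber is $F(W')$ for an orbit datum $W'$ over $K$. The grading of the fiber at a node is constant in the family, so $W'$ has type $\beta$.

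Complete the family at $t=0$, and let $\cE$ be the restriction of its degree-zero part to $\mathcal{U}$. Lemmas \ref{lem:colength} and \ref{lem:count} give $n(\cE)=\exc(f,o)-0=0$.
\end{proof}

\section{Fronts Arising from Linking Numbers}\label{sec:front}

\begin{thm}\label{thm:front}
Let $\alpha$ and $\beta$ be homologous orbit sets not containing $o$. Suppose that $\lk(\alpha-\beta,\gamma)\ge0$ for all but finitely many $\gamma$. Then $\beta$ has an ordered tight smoothing of type $\alpha$.
\end{thm}

We keep these hypotheses throughout the section. We draw $u$ horizontally and $s$ vertically. The symbol $[P]$ is $1$ if the statement $P$ holds and $0$ otherwise.

\subsection{The cost function}
Fix $Z$ with $\partial Z=\alpha-\beta$. A path $\pi$ in $V\setminus(\ta\cup\tb)$ whose endpoints are congruent modulo $L$ projects to a loop in the fiber $T\times\{0\}$. Put $\langle\pi\rangle=-Z\cdot\pi$. This number is invariant under homotopy, under $L$ and under $\varphi$. By our choice of orientation, its value on a counterclockwise loop in $V$ is the number of enclosed labels of $\ta$ minus the number of enclosed labels of $\tb$.

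For $x\in V$, let $\pi_x$ be the path that runs vertically from $0$ and then horizontally to $x$. A horizontal or vertical line contains at most one point of $L_\Q$. So for $m\in L$ the path $\pi_m$ misses $\ta\cup\tb$, and we can put $\kappa(m)=\langle\pi_m\rangle$.

\begin{lemma}\label{lem:kappa}
We have $\kappa(m)\ge0$ for all $m\in L$.
\end{lemma}
\begin{proof}
Let $m\ne0$, and define $x_i\in L_\Q$ by $\varphi^ix_i=x_i-m$. As $i\to\infty$, the points $x_i$ tend to the point with coordinates $(0,s(m))$, which is not in $L_\Q$. So their closed orbits $\gamma_i$ eventually avoid any given finite set of orbits.

Flow $\pi_{x_i}$ for time $i\tau$. This shows that $\frac{i}{|\gamma_i|}\gamma_i-i\,o$ is homologous in $Y\setminus(\alpha\cup\beta)$ to $\varphi^i\pi_{x_i}-\pi_{x_i}$. Hence
$$\tfrac{i}{|\gamma_i|}\lk(\alpha-\beta,\gamma_i)=\langle\pi^{(i)}\rangle,$$
where $\pi^{(i)}$ is $\pi_{x_i}$ followed by the reverse of $\varphi^i\pi_{x_i}+m$. Up to backtracking, this path runs vertically from $0$ to height $s(x_i)$, horizontally to $u=u(m)$, and vertically to $m$. It tends to $\pi_m$. So $\kappa(m)=\langle\pi^{(i)}\rangle\ge0$ for large $i$.
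\end{proof}

For $m,m'\in L$ put $\epsilon_{m,m'}(p)=[s(p)<s(m')]-[s(p)<s(m)]$. For real numbers $a,b,\theta$, define
\begin{align*}
C_\theta(a,b;m,m')=\kappa(m'-m)&+\sum_{p\in\ta}\epsilon_{m,m'}(p)\big([u(p)\le a]-[u(p)\le u(m)]\big)\\
&-\sum_{q\in\tb}\epsilon_{m,m'}(q)\big([\ell_\theta(q)\le b]-[u(q)\le u(m)]\big).
\end{align*}
Both sums are finite. Informally, $C_\theta$ counts labels in a horizontal strip: those of $\ta$ to the left of the line $u=a$, minus those of $\tb$ to the left of the line $\ell_\theta=b$. Each count is infinite, and $\kappa$ gives a meaning to their difference.

The number $\kappa(m'-m)+\kappa(m''-m')-\kappa(m''-m)$ is the value of $\langle\,\cdot\,\rangle$ on the boundary of the oriented rectangle $[u(m),u(m')]\times[s(m'),s(m'')]$. It follows that
\begin{equation}\label{eq:add}
C_\theta(a,b;m,m'')=C_\theta(a,b;m,m')+C_\theta(a,b;m',m'').
\end{equation}
The smoothing will be read off from the function
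\begin{equation}\label{eq:rho}
\rho_\theta(a,b)=\min_{m\in L}C_\theta(a,b;0,m).
\end{equation}

\subsection{Proof of Theorem \ref{thm:front}}
Write $C_\theta(a,b;0,m)=\kappa(m)+A(a,m)-B_\theta(b,m)$, where $A$ and $B_\theta$ are the two sums above. For $a\le a'$ and $b\le b'$,
\begin{equation}\label{eq:mono}
A(a',m)-A(a,m)\ \text{ and }\ B_\theta(b',m)-B_\theta(b,m)\ \text{ are non-decreasing in }s(m).
\end{equation}

\medskip\noindent\textbf{Step 1}: Locate the minimizers.

Let $(a,b,\theta)$ range over a compact set. Then $A(a,m)=O(1+|s(m)|)$. Up to an error of the same size, $-B_\theta(b,m)$ counts the labels of $\tb$ in the triangle bounded by $u=0$, $\ell_\theta=0$ and $s=s(m)$. So it grows like $s(m)^2$. The cost is an integer, it is zero at $m=0$, and $\kappa\ge0$. Therefore the minimum is attained, and $|s(m)|$ is bounded on the minimizers. In particular, on the compact set $\rho$ depends only on the truth values of $u(p)\le a$ and $\ell_\theta(q)\le b$ for finitely many labels $p$ and $q$.

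As $b\to\pm\infty$, the minimizers satisfy $s(m)\to\pm\infty$, uniformly for $(a,\theta)$ in a compact set. To see this, fix $S$ and a lattice point $m_1$ with $s(m_1)>S$. For $s(m)\le S$ and $b\geq0$,
\begin{align*}
C_\theta(a,b;0,m)-C_\theta(a,b;0,m_1)\ \ge\ &\rho_\theta(a,0)-C_\theta(a,0;0,m_1)\\
&+\#\{q\in\tb:\ S<s(q)<s(m_1),\ 0<\ell_\theta(q)\le b\}.
\end{align*}
The right side tends to infinity with $b$. The case $b\to-\infty$ is symmetric. The same argument shows that $s(m)\to\mp\infty$ as $a\to\pm\infty$.

\medskip\noindent\textbf{Step 2}: Obtain a bijection between labels.

We claim that for $a\le a'$ and $b\le b'$,
$$\rho_\theta(a,b)+\rho_\theta(a',b')\ge\rho_\theta(a',b)+\rho_\theta(a,b').$$
Let $m$ and $m'$ be minimizers at $(a,b)$ and $(a',b')$. If $s(m)\le s(m')$, evaluate the cost at $(a',b)$ on $m$ and the cost at $(a,b')$ on $m'$, and use \eqref{eq:mono} for $A$. Otherwise evaluate them on $m'$ and $m$ respectively, and use \eqref{eq:mono} for $B_\theta$. This proves the claim.

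Thus the mixed differences of $\rho_\theta$ define a positive integer-valued measure $\mu_\theta$ on the plane. It is a locally finite sum of atoms lying in $u(\ta)\times\ell_\theta(\tb)$. For $w\in L$, formula \eqref{eq:add} gives
$$\rho_\theta(a+u(w),b+\ell_\theta(w))-\rho_\theta(a,b)=C_\theta(a+u(w),b+\ell_\theta(w);0,w).$$
The right side is a function of $a$ plus a function of $b$. So $\mu_\theta$ is invariant under these translations. The $\varphi$-invariance of $\kappa$ gives $\rho_\theta(e^\tau a,b)=\rho_{\theta+\tau}(a,b)$.

Let $p$ be a point over $\alpha$ of multiplicity $d$. Across $a=u(p)$, the cost of $m$ jumps by $d\,\epsilon_{0,m}(p)$. By Step 1, the jump of $\rho_\theta$ is $-d[s(p)<0]$ for $b\ll0$ and $d-d[s(p)<0]$ for $b\gg0$. So the line $a=u(p)$ has mass $d$.

Now let $\theta$ be irrational, so that $\ell_\theta$ is injective on $L_\Q$. The same argument shows that the mass of the line $b=\ell_\theta(q)$ is the multiplicity of $q$. Hence the atoms of $\mu_\theta$ are the points $(u(p),\ell_\theta(\iota p))$, for an $L$-equivariant bijection $\iota:\ta\to\tb$. Integrating $\mu_\theta$ from $a=-\infty$, where each label $q$ contributes the jump $-[s(q)>0]$, we get
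\begin{equation}\label{eq:jump}
\rho_\theta(a,b')-\rho_\theta(a,b)=\sum_{q\in\tb,\ b<\ell_\theta(q)\le b'}\big([u(\iota^{-1}q)\le a]-[s(q)>0]\big).
\end{equation}
The terms with $|s(q)|$ large vanish. Indeed, $\iota^{-1}q-q$ is bounded, and $u(q)$ is then large with sign opposite to that of $s(q)$.

\medskip\noindent\textbf{Step 3}: Define the front.

For every real $\theta$, let $f_{(p,1)}(\theta)\le\dots\le f_{(p,d)}(\theta)$ be the second coordinates of the atoms of $\mu_\theta$ on the line $a=u(p)$. By Step 2 these functions have the required equivariance.

Fix $p$, and let $\theta$ range over a compact interval. By Step 1 the values $f_p(\theta)$ are bounded, and they have the form $\ell_\theta(q)$ with $q$ in a fixed finite set. The number of atoms on the line $a=u(p)$ with second coordinate at most $b$ is computed from the jump of $\rho_\theta$. It is locally constant in $\theta$, unless $b=\ell_\theta(q)$ for one of these $q$. So $f_p$ is continuous. It can pass from one strand to another only where two of these finitely many strands cross, and this happens at rational times.

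Hence $f$ is an ordered front. Choose a fan containing all its breaks. On each $I_k$ of one period, Step 2 provides a bijection $\iota_k$ with $f_p=\ell(\iota_kp)$. We extend these to all $k$ by $\varphi$.

\medskip\noindent\textbf{Step 4}: Show that $\iota_k^{-1}\iota_{k-1}$ is a product of reflections at $\theta_k$.

The set $\ell_{\theta_k}(\tb)$ is discrete, and it is finite modulo $\ell_{\theta_k}(L)$. Fix an element $b_0$ of it, and put
$$P=\{p\in\ta:f_p(\theta_k)=b_0\},\qquad Q=\{q\in\tb:\ell_{\theta_k}(q)=b_0\}.$$
Both $\iota_{k-1}$ and $\iota_k$ map $P$ bijectively to $Q$. Let $w$ be the generator of $L\cap\ker\ell_{\theta_k}$ with $u(w)>0$.

Take $\zeta>0$ small and $0\le a\le u(w)$. By Step 1, the difference $\rho_\theta(a,b_0+\zeta)-\rho_\theta(a,b_0-\zeta)$ is constant for $\theta$ near $\theta_k$. Apply \eqref{eq:jump} on each side of $\theta_k$. For $\theta$ close enough to $\theta_k$, the sum there equals the sum over $Q$. We obtain
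$$\sum_{q\in Q}\big([u(\iota_{k-1}^{-1}q)\le a]-[u(\iota_k^{-1}q)\le a]\big)=0.$$
Integration over $0\le a\le u(w)$ gives
$$\sum_{q\in Q/\Z w}u\big(\iota_k^{-1}q-\iota_{k-1}^{-1}q\big)=0.$$
So $\iota_k^{-1}\iota_{k-1}$ acts on the free $\Z w$-set $P$ with displacement zero. It is therefore a product of involutions, each exchanging two $\Z w$-orbits. Distinct $\Z w$-orbits in $P$ lie in distinct $L$-orbits, so these involutions extend to reflections at $\theta_k$. Doing this for each $b_0$ modulo $\ell_{\theta_k}(L)$ shows that $f$ is a smoothing of $\beta$.

\medskip\noindent\textbf{Step 5}: Show that $f$ is tight.

By \eqref{eq:strand}, there is $\zeta>0$ such that $|\ell_\theta(q)|>\zeta$ for all $\theta$ and all $q\in\tb$ with $u(q)s(q)>0$. Let $|b|\le\zeta$. If $s(q)>0$ and $\ell_\theta(q)\le b$, then $u(q)\le0$. If $s(q)<0$ and $u(q)\le0$, then $\ell_\theta(q)\le b$. So every term of $-B_\theta(b,m)$ is non-negative. Since $A(0,m)=0$ and $\kappa(m)\geq0$, we conclude that
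$$\rho_\theta(0,b)=0\quad\text{for }|b|\le\zeta.$$

Now take an irrational $\theta$ and a point $q$ over $\beta$ with $|\ell_\theta(q)|<\zeta$. Then $u(q)s(q)<0$. The terms of \eqref{eq:jump} with $a=0$ that belong to the labels at $q$ have sum zero. They are all non-positive or all non-negative, so each one is zero. This says that $u(\iota^{-1}q)$ and $u(q)$ have the same sign.

By \eqref{eq:strand}, wherever $|f_p|<\zeta$ the function $f_p$ is strictly increasing if $u(p)>0$, and strictly decreasing if $u(p)<0$. So $\nu(f_p)\le1$. By parity $\nu(f_p)=\nu(\ell(p))$, and hence $\exc(f,o)=0$. \qed

\section{Degenerations, Hom Inequalities and Duality}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (1), and let $\cE$ be the corresponding family, so that $n(\cE)=0$. The types are homologous by Lemma \ref{lem:homologous}. Formula \eqref{eq:colink} gives $\lk(\alpha-\beta,\gamma)=n(\cE\otimes\cE_\gamma^\vee)\ge0$. So (1) implies (3), and (3) implies (4). Theorem \ref{thm:front} and Proposition \ref{prop:suff} show that (4) implies both (5) and (2). Finally, (2) implies (1) trivially, and (5) implies (1) by Proposition \ref{prop:suff}.
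\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
The determinant of $\cE_\gamma$ has finite order. Choose $d$ such that the MCM module $D$ corresponding to $\cE_\gamma^{\oplus d}$ has trivial determinant. We realize $D$ as an MCM approximation, following \cite{YI}. The syzygy $\Omega D$ also has trivial determinant. So Bourbaki's theorem gives an exact sequence $0\to R^e\to\Omega D\to I\to0$, where $I$ is an ideal of finite colength. It is proper because $D$ is not free. Then $R/I\cong D$ in the singularity category of the Gorenstein ring $R$. By \cite{AB} there is an exact sequence
$$0\to P_1\to P_0\to D\oplus P\to R/I\to0$$
with $P,P_0,P_1$ free. It stays exact under $\Hom(N,-)$ for every MCM module $N$. Let $G_\bullet$ be the complex formed by its first three terms.

Let $\cE$ be a family of bundles, and let $N_0$ and $N_\eta$ be the MCM modules of its two fibers. The complex $\mathcal{N}_\bullet=H^0(\mathcal{U},\cE^\vee\otimes G_\bullet)$ has no $t$-torsion, and its homology is finite over $\C[[t]]$. So the Euler characteristic of $\mathcal{N}_\bullet/t$ equals that of the general fiber, which is $\len\Hom(N_\eta,R_K/IR_K)$. Comparing $\mathcal{N}_\bullet/t$ term by term with $\Hom(N_0,G_\bullet)$ gives
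$$\len\Hom(N_0,R/I)-\len\Hom(N_\eta,R_K/IR_K)=d\big(n(\cE^\vee\otimes\cE_\gamma)-|\gamma|\,n(\cE^\vee)\big).$$

Let $G$ extend $\cE_\gamma$. By \eqref{eq:b}, the function $N\mapsto\len\Hom(N,R/I)-d\,b_G(N^\vee)$ takes the same value on the special and general fibers of any family. The modules $N$ and $M$ in the theorem are joined by the three families in the proof of Proposition \ref{prop:b}. So the difference of lengths in the theorem equals $d\,(b_G(N^\vee)-b_G(M^\vee))$.

Dualizing acts on types by the map $-1$ of $T$. This map preserves the orientation of $Y$, the flow and $o$. So Proposition \ref{prop:b} shows that the difference is $d\cdot\lk(\alpha-\beta,\gamma)$. The last assertion follows from Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:order}]
The number $\lk(\alpha-\beta,\gamma)$ is linear in $\alpha-\beta$. Together with Theorem \ref{thm:main}(4), this gives transitivity, (1) and (2). Replacing $s$ by $-s$ keeps $Y$ and its flow but reverses the orientation, which gives (3).

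Suppose that $\alpha\preceq\beta\preceq\alpha$. Then $\kappa=0$ by Lemma \ref{lem:kappa}. So $\ta$ and $\tb$ have equally many labels in each rectangle $[u(m),0]\times[0,s(m'')]$ with $m,m''\in L$. Since $u(L)$ and $s(L)$ are dense in $\R$, we get $\alpha=\beta$.
\end{proof}

\section{$T_{p,q,r}$-singularities}\label{sec:T}

\begin{proof}[Proof of Corollary \ref{cor:geod}]
For this cusp, $\varphi$ or $\varphi^{-1}$ is conjugate in $GL_2(\Z)$ to
$$\begin{pmatrix}0&-1\\1&p-1\end{pmatrix}\begin{pmatrix}0&-1\\1&q-1\end{pmatrix}\begin{pmatrix}0&-1\\1&r-1\end{pmatrix};$$
see \cite{Na}. Reversing the order of the factors gives a conjugate of the inverse. Dehornoy \cite{De} shows that the geodesic flow on $Y_{p,q,r}$ has Birkhoff sections of genus one with a single boundary orbit. After the boundary is collapsed to a point, their return maps are conjugate to the toral automorphisms given by these products, in both orders. Choose the section whose return map is conjugate to $\varphi$, and call its boundary $\gamma_0$. Translate the collapsed boundary to $0\in T$. We obtain a homeomorphism $Y_{p,q,r}\setminus\gamma_0\cong Y\setminus o$ taking oriented orbits to oriented orbits. We use it to orient $Y_{p,q,r}$.

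Suppose that $\alpha-\beta=\partial Z$ in $Y$. After adding a multiple of the fiber we have $Z\cdot o=0$, and then $Z$ can be chosen disjoint from $o$. So $\alpha$ and $\beta$ are homologous in $Y$ exactly when they are homologous in $Y\setminus o$. Such a chain $Z$ computes the linking numbers in both manifolds, and it does not meet $\gamma_0$. Now apply Theorem \ref{thm:main}.
\end{proof}

For $p,q,r\ge3$, the geodesic $\gamma_0$ cuts the orbifold into two triangles and three discs, each disc containing a cone point \cite{De}. This is the shape of the Seidel Lagrangian used in \cite{CJKR}.

\begin{example}
Take $L=\Z^2$ and $\varphi(x_0,x_1)=(x_1,5x_1-x_0)$, with $(1,1)\in V_+$. Then $R$ is the cusp $T_{3,3,4}$, and $R^\vee$ is $T_{2,3,9}$. The forms $v_k=x_0\circ\varphi^k$ give its minimal resolution. Let $\alpha$ be the sum of the two fixed points $(\frac23,\frac23)$ and $(\frac13,\frac13)$. Let $\beta$ be the orbit $\{(\frac47,\frac37),(\frac37,\frac47)\}$.

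The two displayed strands of $\beta$ cross at $v_0+v_1$. Smoothing this crossing and its translates gives a front of type $\alpha$. For $p=(\frac23,\frac23)$, the difference $f_p-\ell(p)$ is $-\frac2{21}$ on each $v_k$ and $-\frac13$ on each $v_k+v_{k+1}$. For $p=(\frac13,\frac13)$ these signs are reversed. Compared with the straight front, a sign changes only where a value $-\frac13$ on $v_k+v_{k+1}$ becomes $0$. There the values on $v_k$ and $v_{k+1}$ already have opposite signs. So the smoothing is tight.

Thus over $T_{3,3,4}$, every direct sum of rank one modules of these two types is a limit of indecomposable modules of type $\beta$. Over $T_{2,3,9}$ the roles are exchanged: every indecomposable rank two module of type $\beta$ is a limit of direct sums of rank one modules.
\end{example}

\appendix

\section{Classification by Closed Orbits}\label{app}

We prove Theorem \ref{thm:class}. By Lemma \ref{lem:rigid}, $M(W)$ is MCM of rank $\dim W$, and $\Hom(M(W),M(W'))=M(W^*\otimes W')$. The constant term of such a homomorphism is a morphism of orbit data, and taking constant terms respects composition. So $M(W)$ determines $W$. It remains to show that every bundle $\cE$ of rank $r$ on $U$ is some $\cE(W)$. We do this by minimizing an energy over its extensions.

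Use the fan of the minimal resolution. In Section \ref{sec:weighted}, choose $L'$ so that $L'/L$ contains all points of period at most $r$, and choose $j$ divisible by $r!$. Then $E'\cdot E'_k\le0$ for all $k$, and $E'\cdot E'<0$. Among the weighted bundles $F$ with $F_o|_U=\cE$, take one that minimizes the non-negative integer $\delta(F)+\delta(F^\vee)$, computed on $X'$.

\subsection{Splitting along the cycle}
By Drozd--Greuel \cite{DG} (see also \cite[Section 2]{DGK}), an indecomposable bundle on the cycle $E'$ is the push-forward from a cyclic cover of a line bundle of aperiodic multidegree, tensored with a unipotent bundle. So on the infinite chain, $F$ is a sum of $r$ line bundles. Their multidegrees are permuted by $\varphi$, hence fixed by $\varphi^j$. Therefore no non-trivial cover occurs, and
$$F|_{E'}=\bigoplus_{\mathbf d}F^{\mathbf d},$$
where $F^{\mathbf d}$ restricts to a sum of copies of $\cO(d_k)$ on $E'_k$.

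The corresponding idempotents are canonical modulo the radical $J$ of $\operatorname{End}(F|_{E'})$. Their lifts form a homogeneous space under the unipotent group $1+J$. Averaging successively modulo the powers of $J$, we may assume that $\Gamma$ permutes the summands $F^{\mathbf d}$.

Let $D_{\mathbf d}$ be the unique $\Q$-cycle with $D_{\mathbf d}\cdot E'_k=d_k$ for all $k$. We claim that it is integral. On the chain, $F^{\mathbf d}$ has a graded line bundle summand. This is the restriction of $\cO(D)$ for an integral toric divisor $D$ on $\mathfrak{Y}'$. The map $\varphi$ permutes the isomorphism classes of graded line bundle summands of $F$ on the chain. So $\varphi^i$ fixes this class for some $1\le i\le r$. That means $\varphi^iD-D=\operatorname{div}(z^m)$ with $m\in L$. The point $p=(\varphi^i-1)^{-1}m$ lies in $L'$. Hence $D-\operatorname{div}(z^p)$ is integral and $\varphi^i$-invariant. It descends to $D_{\mathbf d}$, which proves the claim.

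\subsection{Lowering the energy}
Let $c$ be the largest coefficient among all the $D_{\mathbf d}$, and suppose that $c\geq1$. Let $Z_{\mathbf d}$ be the reduced sum of the components having coefficient $c$ in $D_{\mathbf d}$. Put
$$Q=\bigoplus_{\mathbf d}F^{\mathbf d}|_{Z_{\mathbf d}},\qquad F'=\ker(F\to Q).$$
The sheaf $Q$ is equivariant and pure of dimension one. So $F'$ is again a weighted bundle extending $\cE$. Moreover $(F')^\vee/F^\vee=\bigoplus(F^{\mathbf d})^\vee(Z_{\mathbf d})|_{Z_{\mathbf d}}$. By \eqref{eq:delta}, passing from $F$ to $F'$ changes the energy by
$$\sum_{\mathbf d}\rk F^{\mathbf d}\,\big(Z_{\mathbf d}\cdot D_{\mathbf d}+Z_{\mathbf d}\cdot(D_{\mathbf d}-Z_{\mathbf d})\big).$$
We have $D_{\mathbf d}\le cE'$ and $D_{\mathbf d}-Z_{\mathbf d}\le(c-1)E'$, with equality along $Z_{\mathbf d}$. Hence
$$Z_{\mathbf d}\cdot D_{\mathbf d}\le c\,Z_{\mathbf d}\cdot E'\le0,\qquad Z_{\mathbf d}\cdot(D_{\mathbf d}-Z_{\mathbf d})\le(c-1)\,Z_{\mathbf d}\cdot E'\le0.$$
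If $Z_{\mathbf d}\ne0$, then $Z_{\mathbf d}\cdot D_{\mathbf d}<0$. Indeed, either $Z_{\mathbf d}=E'$, or $Z_{\mathbf d}$ meets a component of smaller coefficient. So the energy drops, which contradicts the choice of $F$.

Thus all $D_{\mathbf d}\le0$. The same argument for $F^\vee$ gives $D_{\mathbf d}\ge0$. So $F$ is trivial on each component of $E'$, and Lemma \ref{lem:rigid} gives $F\cong F(W)$. Hence $\cE\cong\cE(W)$. \qed

\end{document}
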